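\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1in]{geometry}
\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\theoremstyle{remark}
\newtheorem{rmk}[thm]{Remark}
\newtheorem{conv}[thm]{Convention}
\newcommand{\R}{\mathbb{R}}
\newcommand{\jb}[1]{\langle #1\rangle}
\newcommand{\Lie}{\mathcal{L}}
\newcommand{\K}{\mathcal{K}}
\newcommand{\En}{\mathcal{E}}
\newcommand{\Sy}{\mathcal{S}}
\newcommand{\bu}{\mathbf{u}}
\newcommand{\bb}{\mathbf{b}}
\newcommand{\nn}{\mathfrak{n}}
\DeclareMathOperator{\sech}{sech}
\DeclareMathOperator{\csch}{csch}
\DeclareMathOperator{\Ric}{Ric}
\DeclareMathOperator{\dv}{div}

\title{Global stability of Minkowski space with a translation symmetry\\ for slowly decaying data}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
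\maketitle

\begin{abstract}
We prove the nonlinear stability of Minkowski space for the Einstein--wave map system in $1+2$ dimensions, and hence for the $1+3$ vacuum equations with a translation Killing field, when the data decay like $r^{-\delta}$ for some $\delta>0$. Global stability was previously known for compactly supported data. The range of $\delta$ is optimal: at $\delta=0$, arbitrarily small data can close up the cone at spatial infinity. The proof rests on two estimates. The first is a twisted energy estimate on a family of hyperboloids that fills the whole of Minkowski space. It controls the field itself, needs no assumption on its support, and tolerates perturbations of the metric that do not decay. The second bounds the metric in geodesic normal coordinates, without loss of derivatives, by integrating the curvature along rays. In particular, the exponential map at the origin is a global diffeomorphism.
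\end{abstract}

\section{Introduction}

The subject of this paper is the system
\begin{equation}\label{eq:main}
 \Ric(g)=\psi^*G,\qquad \operatorname{tr}_g\nabla d\psi=0
\end{equation}
for a Lorentzian metric $g$ on a three-manifold and a map $\psi$ into a Riemannian manifold $(N,G)$. We fix coordinates centred at a point of $N$, and treat $\psi$ as vector valued when it is near that point. The main example is the hyperbolic plane, with $\psi=(\gamma,\varpi)$ and $G=2\,d\gamma^2+\frac12e^{-4\gamma}d\varpi^2$. Then \eqref{eq:main} is equivalent to the Einstein vacuum equations for
\begin{equation}\label{eq:4d}
 \mathbf g=e^{-2\gamma}g+e^{2\gamma}(dx^3+\mathsf A)^2,\qquad d\mathsf A=e^{-4\gamma}\star_g d\varpi,
\end{equation}
which is the general metric with a spacelike translation Killing field \cite{Mon,CB}. Such metrics are not asymptotically flat, so the stability theorems \cite{CK,LR} do not apply to them.

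The basic difficulty is explained in \cite{Hu2}. In wave coordinates one component of the metric perturbation solves, to leading order, $\Box h=(\partial_t\psi)^2$. The energy inequality gives
\[
 \|\partial h(T)\|_{L^2}\lesssim\|\partial h(0)\|_{L^2}+\int_0^T\|\partial\psi\|_{L^\infty}\|\partial\psi\|_{L^2}\,dt .
\]
In three space dimensions the integral grows like $\log T$, while in two it grows like $T^{1/2}$. Huneau overcame this by constructing generalized wave coordinates. She first obtained existence up to time $\exp(\epsilon^{-1/2})$ for data of size $\epsilon$ in weighted Sobolev spaces \cite{Hu1}, and then global existence \cite{Hu2}. The global theorem requires the data for $\psi$ to have \emph{compact support}. As she points out, the approximate solution that describes the exterior region costs a derivative of $\psi$, and this loss would enter the wave equation if $\psi$ did not vanish there. To our knowledge the restriction has not been removed, for any rate of decay.

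Slow decay brings a second difficulty. If $\delta<\frac12$, a linear wave with data of size $r^{-\delta}$ decays in general only like $t^{-\delta}$, so the rate $t^{-1/2}$ is not available. Our starting point is the method that Wong \cite{Wo} developed for wave maps on $\R^{1,2}$. He treats the hyperboloids $t^2-r^2=\tau^2$ as hyperbolic planes with the measure $d\mathrm{vol}/\cosh\rho$, and controls the undifferentiated field by means of a Hardy inequality and a twisted derivative. Those hyperboloids fill only the inside of a light cone, and the iteration by which \cite{Wo} reaches non-compact data needs super-exponential decay. We use instead a confocal family of hyperboloids, which starts from the plane $t=0$ and retains the hyperbolic structure of the wave operator. This leads to the following theorem, where $\jb r=(1+r^2)^{1/2}$ and $\mathsf e$ is the Euclidean metric.

\begin{thm}\label{thm:intro}
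Let $\delta>0$ and $0<p<\min(\delta,\frac12)$. For sufficiently small $\epsilon>0$ the following holds. Let $(\R^2,\bar g,\bar k,\psi_0,\psi_1)$ be smooth initial data for \eqref{eq:main} that solve the constraint equations and satisfy, for $j\le16$,
\begin{gather}
 |\partial^j\psi_0|+\jb r|\partial^j\psi_1|\le\epsilon\jb r^{-\delta-j},\qquad
 |\partial^j(\bar g-\mathsf e)|+\jb r|\partial^j\bar k|\le\epsilon\jb r^{-j},\label{eq:hyp1}\\
 |\bar\nabla_{\partial_r}\partial_r|+|\bar k(\partial_r,\cdot)|\le\epsilon\jb r^{-1-\delta}.\label{eq:hyp2}
\end{gather}
Then the maximal globally hyperbolic development is causally geodesically complete, and its exponential map at the origin is a diffeomorphism. In the resulting normal coordinates $|\psi|\lesssim\epsilon(1+|t|+r)^{-p}$. In the case of \eqref{eq:4d}, the vacuum metric $\mathbf g$ is causally geodesically complete as well.
\end{thm}

The metric $\bar g$ cannot be asked to converge to $\mathsf e$, because positive energy produces a deficit angle. Condition \eqref{eq:hyp2} says that the slice is asymptotically a cone, in the sense that its radial lines are nearly geodesics of the spacetime. The data used in \cite{Hu2} are of this form. Every small pair $(\psi_0,\psi_1)$ with the stated decay can be completed to a solution of the constraints whose radial lines are exactly geodesics (Proposition \ref{prop:data}). Section \ref{sec:main} proves a precise version of the theorem for such slices, with bounds on the metric and its curvature, and shows that $\delta=0$ cannot be allowed. Section \ref{sec:slices} passes to general slices.

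Several ingredients have precedents. Separable coordinates for the wave equation are classical \cite{KM}, and so are Cartan's equations for normal coordinates \cite{Car}. Gauges based on geodesics appear in $1+3$ dimensions in the works of Q.~Wang \cite{Wa}, J.~Wang and Yuan \cite{WY}, and Luk, Oh and Warnick \cite{LOW}. Energies corrected with the help of the spectrum of a hyperbolic surface were used for \eqref{eq:main} by Choquet-Bruhat and Moncrief \cite{CBM}. Our flux estimate uses Alinhac's ghost weight \cite{Al}, and our pointwise norm is of the kind studied by Hintz and Vasy near null infinity \cite{HV}. For asymptotically flat data in $1+3$ dimensions, stability under weak decay is due to Bieri \cite{Bi} and Shen \cite{Sh1,Sh2}. We do not recover the rate $t^{-1/2}$ of \cite{Hu2} for compactly supported data, and we do not treat large data.

\section{Hyperboloidal coordinates and Sobolev inequalities}\label{sec:coords}

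We work in the half $t\ge0$ of Minkowski space $(\R^{1,2},\eta)$. Write $x=(x^A)=(t,x^1,x^2)$, let $(r,\vartheta)$ be polar coordinates, and put $u=t-r$, $v=t+r$. Define $\sigma,\rho\ge0$ by
\[
 t=\sinh\sigma\cosh\rho,\qquad r=\cosh\sigma\sinh\rho .
\]
With $U=\sigma-\rho$ and $V=\sigma+\rho$ we have $u=\sinh U$ and $v=\sinh V$. The set $\sigma=0$ is the plane $t=0$, and the other level sets of $\sigma$ are hyperboloids asymptotic to the cones $t=r\tanh\sigma$. We regard $(\rho,\vartheta)$ as polar coordinates on the hyperbolic plane $\mathbb H^2$, with gradient $\nabla$ and Laplacian $\Delta$, and set
\[
 \ell^2=\jb u\jb v=\cosh^2\sigma+\sinh^2\rho,\qquad f^2=\cosh\sigma\cosh\rho\approx\jb v .
\]
Then
\begin{equation}\label{eq:metric}
 \eta=\ell^2(-d\sigma^2+d\rho^2)+r^2d\vartheta^2,\qquad d\mathrm{vol}_\eta=\ell^2f^2\,d\mu,\qquad d\mu=d\sigma\,d\nu,\qquad d\nu=\frac{d\mathrm{vol}_{\mathbb H^2}}{\cosh\rho}.
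\end{equation}
Since $\ell^2/r^2=\csch^2\rho+\sech^2\sigma$, the wave operator is
\begin{equation}\label{eq:box}
 \ell^2\Box_\eta=-\partial_\sigma^2-\tanh\sigma\,\partial_\sigma+\Delta+\sech^2\sigma\,\partial_\vartheta^2 .
\end{equation}
Apart from terms that decay exponentially in $\sigma$, this is the operator that one finds inside the light cone using standard hyperboloids. Here it is valid everywhere.

Let $\mathcal Z$ consist of Klainerman's vector fields \cite{Kl}: the translations $\partial_A$, the rotation $\partial_\vartheta$, the boosts $L_i=t\partial_i+x^i\partial_t$, and the scaling $S=x^A\partial_A$. We write $\Lie^\alpha$ for a string of $|\alpha|$ Lie derivatives along elements of $\mathcal Z$. These commute with the flat connection $\partial$, and they multiply $\eta$ by constants.

\begin{conv}
The norm $|F|$ of a tensor is always the one measured by the observer $n=\ell^{-1}\partial_\sigma$, that is, by the Riemannian metric $\eta+2n^\flat\otimes n^\flat$. Near null infinity it is very different from the Cartesian norm. We set $|F|_j=\sum_{|\alpha|\le j}|\Lie^\alpha F|$. The symbol $F*F'$ denotes a linear combination of contractions, with constant coefficients, formed using $\eta$. Thus $|F*F'|_j\lesssim\sum_{i\le j}|F|_i|F'|_{j-i}$.
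\end{conv}

We use two charts, each with a frame. On $\{\rho\ge\frac12\}$ we take the coordinates $(U,V,\vartheta)$ and the frame $\ell^{-1}\partial_U,\ \ell^{-1}\partial_V,\ r^{-1}\partial_\vartheta$. On $\{\rho\le1\}$ we take the coordinates $(\sigma,y)$, where $y=\sinh\rho\,(\cos\vartheta,\sin\vartheta)$, and the frame $\partial_A$. In both charts $|F|$ is comparable to the size of the frame components of $F$, and $d\mu$ is comparable to Lebesgue measure.

\begin{lem}\label{lem:symbols}
In either chart, $|F|_j$ is comparable to the sum of the absolute values of the coordinate derivatives, of order at most $j$, of the frame components of $F$. Moreover
\[
 |\ell^kF|_j\approx\ell^k|F|_j,\qquad \ell|\partial F|_j\lesssim|F|_{j+1},\qquad |x|_j+|\partial_\sigma|_j\lesssim\ell,\qquad \ell\,|d\log f|_j\lesssim1 .
\]
\end{lem}

\begin{proof}
Let $\Sy$ be the algebra of functions whose coordinate derivatives of all orders are bounded. It suffices to check three facts.
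\begin{enumerate}
\item[(i)] $\mathcal Z$ and the coordinate vector fields generate the same $\Sy$-module.
\item[(ii)] The bracket of $Z\in\mathcal Z$ with a frame vector is an $\Sy$-combination of frame vectors.
\item[(iii)] The frame vectors are $\ell^{-1}\Sy$-combinations of coordinate vector fields, and their connection coefficients lie in $\ell^{-1}\Sy$.
\end{enumerate}
Indeed, the coordinate derivatives of $\log\ell$ and $\log f$ lie in $\Sy$, and so do the frame components of $x/\ell$ and $\partial_\sigma/\ell$. The lemma then follows by induction on $j$.

On $\{\rho\le1\}$ we have $\ell\approx\cosh\sigma$, and the coordinate vector fields generate the same module as the fields $\cosh\sigma\,\partial_A$. So does $\mathcal Z$: for $\sigma\ge2$ the ratio $r/t$ stays away from $1$ and one can solve for $t\partial_A$ in terms of $S,L_1,L_2$, while the remaining set is compact. Facts (ii) and (iii) are clear in this chart.

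On $\{\rho\ge\frac12\}$, let $c(\vartheta)$ be $\cos\vartheta$ or $\sin\vartheta$ according as $i=1$ or $2$. Then
\begin{align*}
 \partial_t&=\sech U\,\partial_U+\sech V\,\partial_V, & \partial_i&=c\,(\sech V\,\partial_V-\sech U\,\partial_U)+c'r^{-1}\partial_\vartheta,\\
 S&=\tanh U\,\partial_U+\tanh V\,\partial_V, & L_i&=c\,(\tanh V\,\partial_V-\tanh U\,\partial_U)+c'(t/r)\partial_\vartheta .
\end{align*}
All coefficients lie in $\Sy$. Conversely, the fields $\sech U\,\partial_U$ and $\tanh U\,\partial_U$ are $\Sy$-combinations of $\mathcal Z$. Hence so is $\partial_U$, because $\sech^2+\tanh^2=1$, and likewise $\partial_V$. This proves (i).

Put $\kappa=\ell/r=(\csch^2\rho+\sech^2\sigma)^{1/2}$. The functions $\kappa$, $\kappa^{-1}\csch\rho$, $\kappa^{-1}\sech\sigma$ and the derivatives of $\log\kappa$ lie in $\Sy$. The frame is $\ell^{-1}(\partial_U,\partial_V,\kappa\partial_\vartheta)$, so (ii) reduces to showing that the $U$- and $V$-derivatives of the $\partial_\vartheta$-component of $Z$ lie in $\kappa\Sy$. This holds because $r^{-1}=\sech\sigma\csch\rho$ and $t/r=\tanh\sigma\coth\rho$. Finally, by \eqref{eq:metric} the connection coefficients are $\ell^{-1}$ times derivatives of $\log\ell$ and $\log r$, which gives (iii).
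\end{proof}

Our estimates will be made on the compact sets
\[
 \K=\K_\lambda=\{\sigma\ge0,\ \sigma+\tfrac12\log\cosh\rho\le\lambda\},\qquad\lambda\ge1 .
\]
They are star-shaped about the origin, because $S\sigma$ and $S\rho$ equal $\frac12(\tanh V\pm\tanh U)\ge0$. The top of $\K$ has conormal $d\sigma+\frac12\tanh\rho\,d\rho$, so it is uniformly spacelike with respect to our norm. A \emph{cell} is a set $B=\K\cap\{i\le\sigma\le i+1,\ k\le\rho\le k+1\}$ with $i,k$ integers.

From now on we fix $0<p<q<\min(\delta,\frac12)$, and implicit constants may depend on $p,q,\delta$ and $G$, but not on $\lambda$. Define
\[
 w=e^{p\sigma}(\cosh\rho)^q\gtrsim\jb v^p,\qquad \|F\|^2=\int_\K w^2|F|^2\,d\mu,\qquad \|F\|_{\mathrm{loc}}=\sup_B\|F\|_{L^2(B,d\mu)} .
\]
The next lemma is a spacetime version of the global Sobolev inequality of \cite{Wo}.

\begin{lem}\label{lem:sobolev}
For smooth tensor fields $F,F'$ on $\K$,
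\begin{gather*}
 \sup_\K w|F|_j\lesssim\big\||F|_{j+2}\big\|,\qquad
 \big\||F'|_i|F|_j\big\|\lesssim\big\||F'|_i\big\|_{\mathrm{loc}}\big\||F|_{j+2}\big\|,\\
 \big\|w|F'|_i|F|_j\big\|_{L^2(\K\cap\{\sigma=0\},d\nu)}\lesssim\big\||F'|_{i+1}\big\|_{\mathrm{loc}}\big\||F|_{j+2}\big\| .
\end{gather*}
\end{lem}

\begin{proof}
In our charts the sets $\K_\lambda$, $\lambda\ge1$, are uniformly Lipschitz domains. Let $B^*$ be the union of the cells within distance $3$ of $B$ in the $(\sigma,\rho)$-plane. By Lemma \ref{lem:symbols} and the usual Sobolev and trace inequalities in three dimensions,
\[
 \sup_B|F|_j\lesssim\big\||F|_{j+2}\big\|_{L^2(B^*)},\qquad \big\||F'|_i\big\|_{L^2(B\cap\{\sigma=0\})}\lesssim\big\||F'|_{i+1}\big\|_{L^2(B^*)} .
\]
The weight $w$ is comparable to a constant on $B^*$, and the sets $B^*$ have bounded overlap. Square and sum over $B$.
\end{proof}

\section{Decay of linear waves: twisted energy}\label{sec:energy}

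In this section we estimate a function $\phi$ and a covector field $\Phi$, which should be thought of as the frame derivatives of $\phi$. Let $h$ be a $(1,1)$-tensor field on $\K$ and put $e_A=\partial_A+h^B{}_A\partial_B$. The failure of $(\phi,\Phi)$ to solve the wave equation in first order form is measured by
\[
 \mathcal R[\phi,\Phi]=\ell\,|e_A\phi-\Phi_A|+\ell^2|\eta^{AB}e_A\Phi_B|+\ell^2|e_A\Phi_B-e_B\Phi_A| ,
\]
where $e_A$ acts on Cartesian components. The quantity to be controlled is
\[
 E[\phi,\Phi]^2=\|\phi\|^2+\|\ell\Phi\|^2+\sup_{0<s\le1}\frac1s\int_{\K\cap\{|u|\le s\}}\big(\phi^2+\Phi(\partial_V)^2\big)\,d\mu .
\]

\begin{prop}\label{prop:energy}
There is $\beta_0>0$ such that, if $|h|+\ell|\partial h|\le\beta\le\beta_0$ and $x_Bh^B{}_A=0$ on $\K$, then
\[
 E[\phi,\Phi]^2\lesssim\int_{\K\cap\{\sigma=0\}}w^2(\phi^2+\ell^2|\Phi|^2)\,d\nu+\big\|\mathcal R[\phi,\Phi]\big\|^2 .
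\]
\end{prop}

\begin{rmk}
No decay of $h$ is assumed. This matters because the metric will not converge to $\eta$. The last term in $E$ is a flux through the light cone, averaged over thin strips. It is needed in Section \ref{sec:normal}, and it is the only reason for the condition $x_Bh^B{}_A=0$, which will be supplied by the Gauss lemma.
\end{rmk}

\begin{proof}
\emph{The flat case.} Suppose first that $\Box_\eta\phi=0$, and put $\chi=f\phi$. Let $\dv$ be the divergence on $\mathbb H^2$ with respect to $d\nu$. Conjugating \eqref{eq:box} by $f$ removes the damping term and produces a constant $\frac14$, which cancels against the bottom of the spectrum of $\mathbb H^2$. What remains is
\[
 \chi_{\sigma\sigma}-\dv\nabla\chi-\sech^2\sigma\,\chi_{\vartheta\vartheta}+\big(\tfrac34\sech^2\rho-\tfrac14\sech^2\sigma\big)\chi=0 .
\]
Let $b=q-p$ and $m=b^2+\frac34\sech^2\rho$, and define
\[
 \mathfrak e=\chi_\sigma^2+|\nabla\chi|_{\mathbb H^2}^2+\sech^2\sigma\,\chi_\vartheta^2+m\chi^2,\qquad
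 \mathfrak f=2\chi_\sigma\big(\nabla\chi+\sech^2\sigma\,\chi_\vartheta\,\partial_\vartheta\big).
\]
Then
\[
 \partial_\sigma\mathfrak e-\dv\mathfrak f=2\big(b^2+\tfrac14\sech^2\sigma\big)\chi\chi_\sigma-2\tanh\sigma\sech^2\sigma\,\chi_\vartheta^2\le\Big(b+\frac{\sech^2\sigma}{4b}\Big)\mathfrak e .
\]
Take the weight
\[
 W=\exp\Big((2p-1)\sigma-\frac{\tanh\sigma}{4b}\Big)(\cosh\rho)^{2q-1}\approx\frac{w^2}{f^2}.
\]
It does not depend on $\vartheta$, and $|\partial_\rho\log W|\le1-2q$. Hence $|\mathfrak f(W)|\le(1-2q)W\mathfrak e$, and
\begin{equation}\label{eq:flat}
 \partial_\sigma(W\mathfrak e)-\dv(W\mathfrak f)\le(2p-1+b+1-2q)W\mathfrak e=-bW\mathfrak e .
\end{equation}

\emph{The current.} For a general pair $(\phi,\Phi)$ introduce the twisted derivative $\Pi=\Phi+\phi\,d\log f$, and set
\[
 Q_{AB}=\Pi_A\Pi_B-\tfrac12\eta_{AB}\big(\eta^{CD}\Pi_C\Pi_D+\ell^{-2}m\phi^2\big),\qquad J^A=-W\,Q^A{}_B(\partial_\sigma)^B .
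\]
The vector $J$ is causal and future directed. Write $\mathsf u^2=\phi^2+\ell^2|\Phi|^2$. Since $m\ge b^2$,
\begin{equation}\label{eq:Jsize}
 \mathsf u^2\approx m\phi^2+\ell^2|\Pi|^2,\qquad \ell f^2|J|\lesssim w^2\mathsf u^2 .
\end{equation}
If $\Phi=d\phi$, then $f\Pi=d\chi$, and by \eqref{eq:metric} the left side of \eqref{eq:flat} equals $2\ell^2f^2\partial_AJ^A$.

Now expand $e_AJ^A$ by the Leibniz rule. The terms containing derivatives of $\Pi$ are
\[
 -W\big[(e_A\Pi^A)\Pi_B+\Pi^A(e_A\Pi_B-e_B\Pi_A)\big](\partial_\sigma)^B ,
\]
so derivatives of $\Phi$ enter only through their trace and antisymmetric part. Discard those, and replace $e_A\phi$ by $\Phi_A$. This changes $\ell^2f^2e_AJ^A$ by $O(w^2\mathsf u\mathcal R)$. Where $e_A$ falls on $W$, $\partial_\sigma$, $d\log f$ or $\ell^{-2}m$, replace it by $\partial_A$. By Lemma \ref{lem:symbols} this costs $O(\beta w^2\mathsf u^2)$.

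We are left with a quadratic form in $(\phi,\Phi)$. At any point it equals $\ell^2f^2\partial_AJ^A$, computed for the affine solution of $\Box_\eta\phi=0$ with the given value and gradient. By \eqref{eq:flat} it is at most $-cw^2\mathsf u^2$. Put $\tilde J^B=J^B+h^B{}_AJ^A$, so that $\partial_B\tilde J^B=e_AJ^A+(\partial_Bh^B{}_A)J^A$. Using \eqref{eq:Jsize} for the last term, we obtain
\begin{equation}\label{eq:div}
 \ell^2f^2\,\partial_B\tilde J^B\le-(c-C\beta)w^2\mathsf u^2+Cw^2\mathsf u\,\mathcal R .
\end{equation}

\emph{The flux.} Multiply $\tilde J$ by the Lipschitz function $\zeta=2-\tanh(u/s)$, with $0<s\le1$. This adds to the divergence the term $-s^{-1}\sech^2(u/s)\,\tilde J(u)$. We have $J(u)=2WQ(\partial_\sigma,\partial_v)$, where $\partial_\sigma=\jb u\partial_u+\jb v\partial_v$ and $Q(\partial_u,\partial_v)\ge\frac14\ell^{-2}m\phi^2$. Therefore
\[
 \ell^2f^2J(u)\gtrsim w^2\big(\Pi(\partial_V)^2+m\phi^2\big)\gtrsim w^2\big(\Phi(\partial_V)^2+\phi^2\big).
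\]
The condition $x_Bh^B{}_A=0$ says that $h$ annihilates $u\,dv+v\,du$. It also forces $h(0)=0$, so $|h|\lesssim\beta\min(1,v)$. Since $|dv|\lesssim\jb v/\ell$,
\[
 |h^B{}_A\partial_Bu|=\frac{|u|}{v}\,|h^B{}_A\partial_Bv|\lesssim\frac{\beta|u|}{\ell}.
\]
As $s^{-1}|u|\sech^2(u/s)\le1$, the difference between $\tilde J(u)$ and $J(u)$ contributes only $O(\beta w^2\mathsf u^2)$. For small $\beta_0$ we conclude that
\[
 \ell^2f^2\,\partial_B(\zeta\tilde J^B)\le-cw^2\mathsf u^2-\frac cs\sech^2(u/s)\,w^2\big(\phi^2+\Phi(\partial_V)^2\big)+Cw^2\mathcal R^2 .
\]
Integrate over $\K$ with respect to $d\mu$. On the top of $\K$ the conormal remains timelike after $I+h$ is applied to it, so the flux there is nonnegative. On $\sigma=0$ the flux density is $O(w^2\mathsf u^2)$. Since $w\ge1$, the result follows.
\end{proof}

\section{The metric in normal coordinates}\label{sec:normal}

Let $(M,g,\psi)$ solve \eqref{eq:main}. Choose an orthonormal frame at a point $o$, use it to identify $T_oM$ with $\R^{1,2}$, and transport it in parallel along the geodesics from $o$. Pull back by $\exp_o$ the map $\psi$, the frame components $\Psi_A$ of $d\psi$ and $R^A{}_{BCD}$ of the curvature, the dual coframe, and the connection forms. Write the last two as
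\[
 \theta^A=(\delta^A_C+a^A{}_C)\,dx^C,\qquad \omega^A{}_B=\omega^A{}_{BC}\,dx^C .
\]
We treat $\Psi,R,a,\omega$ as tensor fields on Minkowski space. In three dimensions the Ricci tensor determines the curvature, so \eqref{eq:main} gives
\begin{equation}\label{eq:R}
 R=G(\psi)*\Psi*\Psi .
\end{equation}

By construction $\theta^A(S)=x^A$ and $\omega(S)=0$. Contracting the structure equations
\begin{equation}\label{eq:structure}
 d\theta^A+\omega^A{}_B\wedge\theta^B=0,\qquad d\omega^A{}_B+\omega^A{}_C\wedge\omega^C{}_B=\tfrac12R^A{}_{BCD}\,\theta^C\wedge\theta^D
\end{equation}
with $S$ yields Cartan's equations for the components,
\[
 (S+1)\omega^A{}_{BC}=R^A{}_{BDE}\,x^D(\delta^E_C+a^E{}_C),\qquad (S+1)a^A{}_C=\omega^A{}_{BC}\,x^B .
\]
Let $F_s$ denote the pull-back of a tensor $F$ by the dilation $x\mapsto sx$. Thus $a_s(x)=a(sx)$, $\Psi_s(x)=s\Psi(sx)$, $\omega_s(x)=s\omega(sx)$ and $R_s(x)=s^2R(sx)$. Integrating along rays gives
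\begin{equation}\label{eq:cartan}
 \omega_s=\int_0^sR_{s'}*x*(I+a_{s'})\,\frac{ds'}{s'},\qquad a_s=\frac1s\int_0^s\omega_{s'}*x\,ds' .
\end{equation}
Since $\omega_{AB}$ is antisymmetric, we also get the Gauss lemma $x_Aa^A{}_C=0$.

Where $a$ is small, the frame is $e_A=\partial_A+h^B{}_A\partial_B$ with $h=(I+a)^{-1}-I$, and $x_Bh^B{}_A=0$. If $\Gamma$ denotes the Christoffel symbols of $G$, the wave map equation says that
\begin{equation}\label{eq:field}
 e_A\psi=\Psi_A,\qquad H_{AB}:=e_A\Psi_B-\omega^C{}_B(e_A)\Psi_C+\Gamma(\psi)(\Psi_A,\Psi_B)\ \text{ is symmetric and trace-free}.
\end{equation}

We set
\[
 \En=\En(\lambda)=\sum_{|\alpha|\le6}E[\Lie^\alpha\psi,\Lie^\alpha\Psi],
\]
where a sum over the target components is understood. Lemma \ref{lem:sobolev} gives
\begin{equation}\label{eq:ptw}
 |\psi|_4+\ell|\Psi|_4\lesssim\En/w\lesssim\En\jb v^{-p}.
\end{equation}

\begin{prop}\label{prop:geometry}
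If $\exp_o$ is defined on $\K$ and $\En$ is sufficiently small, then
\[
 \sup_\K\big(|a|_4+\ell|\omega|_4\big)+\big\||a|_6+\ell|\omega|_6\big\|_{\mathrm{loc}}\lesssim\En^2 ,
\]
and the same holds with $h$ in place of $a$.
\end{prop}

\begin{rmk}
The connection is controlled with as many derivatives as $\Psi$, and any $p>0$ is enough. The delicate point is that a cell on the light cone, far from the origin, is joined to the origin by rays that pass through extremely thin strips. A spacetime $L^2$ bound does not control averages over such strips. However, the only component of $\Psi$ that is not damped along the way is the one controlled by the flux.
\end{rmk}

\begin{proof}
\emph{Reduction to the curvature.} Fix $x\in\K$. All norms in this step are taken at $x$. Put
\[
 M_j=\int_0^1\ell^2|R_s|_j\,\frac{ds}s,\qquad A_j=\sup_{0<s\le1}\big(|a_s|_j+\ell|\omega_s|_j\big).
\]
Apply $\Lie^\alpha$ to \eqref{eq:cartan} and use $|x|_j\lesssim\ell$. This gives $A_j\lesssim M_j+\sum_{i+k\le j}M_iA_k$. If $M_4$ is small, we deduce first $A_4\lesssim M_4$ and then $A_6\lesssim M_6$. It is therefore enough to prove that
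\begin{equation}\label{eq:M}
 \sup_\K M_4+\|M_6\|_{\mathrm{loc}}\lesssim\En^2 .
\end{equation}
The claim for $h$ then follows from the chain rule.

\emph{The effect of dilation.} For $0<s\le1$ let
\[
 \xi_u=\frac{s\jb u}{\jb{su}}\approx\min(1,s\jb u),\qquad \xi_v=\frac{s\jb v}{\jb{sv}}\approx\min(1,s\jb v),\qquad\text{so that}\quad \xi_u\le \xi_v\le1 .
\]
The dilation sends the vectors $\partial_U$, $\partial_V$, $(\ell/r)\partial_\vartheta$ at $x$ to the corresponding vectors at $sx$, multiplied by $\xi_u$, $\xi_v$, $(\xi_u\xi_v)^{1/2}$ respectively. Hence, for any covector field $\Phi$,
\begin{equation}\label{eq:dil}
 (\ell|\Phi_s|)(x)\lesssim \xi_v\,|\Phi(\partial_V)|(sx)+(\xi_u\xi_v)^{1/2}(\ell|\Phi|)(sx).
\end{equation}
Also $\Lie^\alpha(F_s)=s^k(\Lie^\alpha F)_s$, where $k\ge0$ is the number of translations in $\alpha$. So \eqref{eq:ptw} implies
\begin{equation}\label{eq:low}
 |\psi_s|_4\lesssim\En,\qquad \ell|\Psi_s|_4\lesssim\En\,\xi_v\jb{sv}^{-p}.
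\end{equation}
For all $c,c'>0$ we have
\begin{equation}\label{eq:int}
 \int_0^1\xi_v^{\,c}\jb{sv}^{-c'}\frac{ds}s\lesssim1\qquad\text{uniformly in }v .
\end{equation}
Together with \eqref{eq:R}, this proves the bound for $M_4$.

\emph{Top order.} Fix a cell $B$. On it $\jb u$ and $\jb v$, and hence $\xi_u$ and $\xi_v$, are comparable to constants. Since $d\mu\approx\jb u^{-1}\jb v^{-2}d\mathrm{vol}_\eta$,
\begin{equation}\label{eq:jac}
 \int_B|F(sx)|^2\,d\mu(x)\approx\frac1{\xi_u\xi_v^2}\int_{sB}|F|^2\,d\mu
\end{equation}
for any function $F$. Note that $sB\subset\K$. Let $(\phi,\Phi)=(\Lie^\alpha\psi,\Lie^\alpha\Psi)$ with $|\alpha|\le6$. We claim that
\begin{equation}\label{eq:strip}
 \int_{sB}\big(\phi^2+\Phi(\partial_V)^2\big)\,d\mu\lesssim \xi_u\,\En^2 .
\end{equation}
If $s\jb u$ is small on $B$, then $sB$ lies in a strip $\{|u|\le C\xi_u\}$ with $C\xi_u\le1$, and we use the flux term in $E$. Otherwise $\xi_u\approx1$, and we use the first two terms in $E$. Now \eqref{eq:dil}, \eqref{eq:jac} and \eqref{eq:strip} give
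\[
 \big\|\ell|\Psi_s|_6\big\|_{L^2(B)}\lesssim \xi_v^{-1/2}\En,\qquad \big\||\psi_s|_6\big\|_{L^2(B)}\lesssim \xi_v^{-1}\En .
\]
By \eqref{eq:R} we have $|R_s|_6\lesssim|\Psi_s|_4|\Psi_s|_6+|\psi_s|_6|\Psi_s|_4^2$. With \eqref{eq:low}, this yields
\[
 \big\|\ell^2|R_s|_6\big\|_{L^2(B)}\lesssim\En^2\,\xi_v^{1/2}\jb{sv}^{-p}.
\]
Minkowski's inequality and \eqref{eq:int} complete the proof of \eqref{eq:M}.
\end{proof}

The same equations solve the constraints. We say that an initial data set on $\R^2$ is in \emph{radial gauge} if the Cartesian coordinates are normal coordinates for $\bar g$ and $\bar k(\partial_r,\partial_r)=0$. This means that the slice is swept out by spacetime geodesics through its origin. The free data are $\psi_0$ and the normal derivative $\psi_1$, and we assume that they are smooth and satisfy
\begin{equation}\label{eq:free}
 \sum_{j\le10}\jb r^{\delta+j}\big(|\partial^j\psi_0|+\jb r|\partial^j\partial\psi_0|+\jb r|\partial^j\psi_1|\big)\le\epsilon .
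\end{equation}

\begin{prop}\label{prop:data}
If $\epsilon$ is small, then \eqref{eq:free} determines exactly one initial data set in radial gauge. It is smooth, and $\bar g-\mathsf e$ and $\bar k$ are $O(\epsilon^2)$ in $C^{10}$ and $C^9$ respectively. In its development, $\exp_o$ maps the plane $t=0$ identically onto the initial slice, and on that plane
\begin{equation}\label{eq:Psi0}
 \sum_{j\le10}\jb r^{1+\delta+j}|\partial_{1,2}^j\Psi|\lesssim\epsilon .
\end{equation}
\end{prop}

\begin{proof}
We look for the restrictions of $\theta$ and $\omega$ to the plane. When $a$ is small, $\theta$ maps each tangent plane of $\R^2$ onto a spacelike plane in $\R^{1,2}$, with future unit normal $\nn$. Define $\Psi$ by $\Psi(\theta(X))=X\psi_0$ and $\Psi(\nn)=\psi_1$. It is linear in $(d\psi_0,\psi_1)$, with coefficients that are smooth in $a$. With \eqref{eq:R}, the equations \eqref{eq:cartan} become a fixed point problem for $a$.

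Use the norm $\sup\sum_{j\le10}\jb r^j|\partial^ja|$. On a small ball, the function $\jb r^2R_s$, its first ten weighted derivatives, and their Lipschitz constants with respect to $a$ are $O(\epsilon^2\xi_v^2\jb{sr}^{-2\delta})$. By \eqref{eq:int} the problem is a contraction. Its solution satisfies \eqref{eq:Psi0}, and $a$ and $\jb r\omega$ have norm $O(\epsilon^2)$. Each further derivative solves a linear Volterra equation along the rays, so the solution is smooth.

The pair $(a(S),\omega(S))$ solves a homogeneous linear system along the rays, and so it vanishes. Thus \eqref{eq:structure} holds after contraction with $S$. On a surface, this means that \eqref{eq:structure} holds. Put $\bar g=\eta(\theta,\theta)$ and $\bar k=\eta(d\nn+\omega\nn,\theta)$. The first structure equation says that $\bar k$ is symmetric and that $\omega$ induces the Levi-Civita connection of $\bar g$. The second gives the Gauss and Codazzi equations, which are the constraints.

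In the development, $\theta$ and $\nn$ identify $TM$ along the slice with $\R^2\times\R^{1,2}$, and they identify the spacetime connection with $d+\omega$. Since $\theta(S)=x$ and $\omega(S)=0$, the rays are geodesics and the frame is parallel along them. Conversely, any data set in radial gauge gives a solution of \eqref{eq:cartan} by parallel transport, and this system has a unique solution along each ray.
\end{proof}

\section{The two-dimensional Einstein--wave map system}\label{sec:main}

We can now state the precise form of the result. Recall that $0<p<q<\min(\delta,\frac12)$.

\begin{thm}\label{thm:main}
Let $(M,g,\psi)$ be the maximal globally hyperbolic development of the radial gauge data determined by \eqref{eq:free}. If $\epsilon$ is sufficiently small, then $\exp_o:\R^{1,2}\to M$ is a diffeomorphism and $(M,g)$ is causally geodesically complete. We have $\sup_\lambda\En(\lambda)\lesssim\epsilon$, and for $t\ge0$
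\begin{align*}
 |\psi|_4+\ell|\Psi|_4&\lesssim\epsilon\,e^{-p\sigma-q\rho}\lesssim\epsilon\jb{t+r}^{-p},\\
 |a|_4+\ell|\omega|_4&\lesssim\epsilon^2,\\
 \ell^2|R|_4&\lesssim\epsilon^2\jb{t+r}^{-2p}.
\end{align*}
The time-reversed estimates hold for $t\le0$. In the case of \eqref{eq:4d}, the metric $\mathbf g$ is causally geodesically complete.
\end{thm}

\begin{rmk}[Optimality]
The theorem is false for $\delta=0$. Take $N=\R$, $\psi_0=\epsilon\sin\log\jb r$ and $\psi_1=0$. The radial gauge data are $\bar k=0$ and $\bar g=dr^2+\varrho(r)^2d\vartheta^2$, where
\[
 \varrho''=-\tfrac12(\psi_0')^2\varrho,\qquad \varrho(0)=0,\qquad \varrho'(0)=1 .
\]
While positive, $\varrho$ is concave. It cannot stay above $cr$ for any $c>0$, because $\int(\psi_0')^2r\,dr=\infty$ would then force $\varrho'\to-\infty$. So either $\varrho$ has a positive zero or $\varrho/r\to0$. For every $\epsilon>0$ the deficit angle reaches $2\pi$, and the metric is not close to the flat one.
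\end{rmk}

The proof is a continuity argument in $\lambda$, based on the following estimate.

\begin{prop}[Bootstrap]\label{prop:boot}
There are $\beta,C>0$, independent of $\lambda\ge1$ and of small $\epsilon$, with the following property. If $\exp_o$ is defined on $\K_\lambda$, $\psi$ takes values in the chart there, and $\En(\lambda)\le\beta$, then $\En(\lambda)\le C\epsilon$.
\end{prop}

\begin{proof}
Write $\bu=(\psi,\ell\Psi)$ and $\bb=(h,\ell\omega)$. By \eqref{eq:ptw}, Lemma \ref{lem:symbols} and Proposition \ref{prop:geometry},
\begin{equation}\label{eq:sizes}
 \sup|\bu|_4+\big\||\bu|_6\big\|\lesssim\En,\qquad \sup|\bb|_4+\big\||\bb|_6\big\|_{\mathrm{loc}}\lesssim\En^2 .
\end{equation}
In particular, for small $\beta$ the tensor $h$ satisfies the hypotheses of Proposition \ref{prop:energy}.

\emph{The sources.} Apply $\Lie^\alpha$, $|\alpha|\le6$, to \eqref{eq:field}. The tensor $\Lie^\alpha H$ is again symmetric and trace-free, because the fields in $\mathcal Z$ are conformal. The commutators with $e_A$ are sums of terms
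\[
 \Lie^{\alpha_1}h*\partial\Lie^{\alpha_2}\psi\quad\text{and}\quad\Lie^{\alpha_1}h*\partial\Lie^{\alpha_2}\Psi,\qquad |\alpha_1|+|\alpha_2|\le6,\quad|\alpha_2|\le5 .
\]
The other terms are derivatives of order at most six of $(I+h)*\omega*\Psi$ and of $\Gamma(\psi)*\Psi*\Psi$. Use $\ell|\partial F|_j\lesssim|F|_{j+1}$. In each product no factor carries more than six derivatives, and at most one carries more than four. Therefore
\[
 \mathcal R[\Lie^\alpha\psi,\Lie^\alpha\Psi]\lesssim\big(|\bb|_4+|\bu|_4\big)|\bu|_6+|\bb|_6|\bu|_4 .
\]
By \eqref{eq:sizes} and Lemma \ref{lem:sobolev}, the norm $\|\cdot\|$ of the right side is $O(\En^2)$.

\emph{The initial energy.} On $t=0$ we have $\ell=\jb r$ and $d\nu=\jb r^{-2}dx^1dx^2$. Near that plane, the fields $\mathcal Z$ generate the same $\Sy$-module as $\ell\partial_A$. Moving every nonlinear term in \eqref{eq:field} to the right gives
\[
 \partial_t\psi=\Psi_0+\dots,\qquad\partial_t\Psi_0=\partial_1\Psi_1+\partial_2\Psi_2+\dots,\qquad\partial_t\Psi_i=\partial_i\Psi_0+\dots .
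\]
The omitted terms, multiplied by $\ell$ in the first equation and by $\ell^2$ in the others, have $|\cdot|_5$ bounded by $C\En|\bu|_6+C|\bb|_5|\bu|_4$. Eliminate the time derivatives one at a time, and use \eqref{eq:free} and \eqref{eq:Psi0}. After absorbing $C\En|\bu|_6$, we find
\[
 |\bu|_6\lesssim\epsilon\jb r^{-\delta}+|\bb|_5|\bu|_4\qquad\text{on }t=0 .
\]
Since $q<\delta$, the last inequality of Lemma \ref{lem:sobolev} gives $\|w|\bu|_6\|_{L^2(\K\cap\{\sigma=0\},d\nu)}\lesssim\epsilon+\En^3$.

Proposition \ref{prop:energy} now yields $\En\lesssim\epsilon+\En^2$, which proves the claim when $\beta$ is small.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}]
\emph{Global existence.} We use the standard local theory for \eqref{eq:main}: existence, uniqueness and Cauchy stability in wave coordinates, with a lifespan controlled by the $H^3\times H^2$ norm of the data and with persistence of regularity \cite{CB}, together with the existence of the maximal development \cite{CBG}.

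The domain $\mathcal O$ of $\exp_o$ is open and contains the plane $t=0$. Let $\mathcal I$ be the set of $\lambda\ge1$ for which the hypotheses of Proposition \ref{prop:boot} hold. By Cauchy stability on a fixed compact set, $1\in \mathcal I$ when $\epsilon$ is small. If also $C\epsilon\le\beta/2$, then $\mathcal I$ is relatively open in $[1,\infty)$, because $\K_\lambda$ is compact and $\En$ is continuous in $\lambda$.

Suppose that $\lambda=\sup \mathcal I<\infty$. For $\lambda'<\lambda$, the pulled-back metric $\eta(\theta,\theta)$ and the map $\psi$ are bounded in $C^4(\K_{\lambda'})$, uniformly in $\lambda'$. The top of $\K_{\lambda'}$ is uniformly spacelike, and every past-directed causal curve in $\K_{\lambda'}$ continues to $t=0$. So $\K_{\lambda'}$ is a development of a disc in the initial slice, and $\exp_o$ embeds it in $M$ with acausal top.

Let $x$ lie on the top of $\K_\lambda$, with $t>0$, and let $x'$ be the point where the segment from $0$ to $x$ meets the top of $\K_{\lambda'}$. A disc of fixed size about $x'$ in that top carries smooth data with uniform $C^4\times C^3$ bounds. The disc is part of a Cauchy surface of $M$ \cite{BS}. By local existence and maximality, $M$ contains a neighbourhood of $\exp_o(x')$ whose size does not depend on $\lambda'$. Since $x'\to x$ as $\lambda'\to\lambda$, the geodesic $s\mapsto\exp_o(sx)$ continues beyond $s=1$. Thus $\K_\lambda\subset\mathcal O$, and $\lambda\in \mathcal I$ by continuity. This contradicts openness, so $\mathcal I=[1,\infty)$.

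The same argument applies for $t\le0$. The stated estimates follow from \eqref{eq:ptw}, Proposition \ref{prop:geometry} and \eqref{eq:R}. Along a causal curve in $t\ge0$ the function $\sigma$ is monotone and $|d\rho/d\sigma|\le2$. Hence $\{t=0\}$ is a Cauchy surface for the pulled-back metric on $\R^{1,2}$, and $\exp_o$ is an embedding.

\emph{Completeness.} Consider a future-directed causal curve in $t\ge0$, with parameter $s$ and tangent $P^Ae_A$, such that
\begin{equation}\label{eq:force}
 |dP/ds|\lesssim\epsilon\,\ell^{-1}|P|^2 .
\end{equation}
Geodesics satisfy this, by the bound on $\omega$. Let $\mathsf E=-\eta(P,\partial_\sigma)\approx\ell|P|$. Then
\[
 \frac{d\sigma}{ds}=(1+O(\epsilon))\frac{\mathsf E}{\ell^2},\qquad \frac{d\mathsf E}{ds}=-\tfrac12(\Lie_{\partial_\sigma}\eta)(P,P)+O\big(\epsilon\,\mathsf E^2\ell^{-2}\big).
\]
By \eqref{eq:metric},
\[
 \tfrac12\Lie_{\partial_\sigma}\eta=(\partial_\sigma\log\ell)\,\eta+(\tanh\sigma-\partial_\sigma\log\ell)\,r^2d\vartheta^2,\qquad 0\le\partial_\sigma\log\ell\le\tanh\sigma .
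\]
As $-\eta(P,P)\le\mathsf E^2\ell^{-2}$, we obtain $d\log\mathsf E/d\sigma\le1+C\epsilon$. An inextendible geodesic must therefore have $\sigma\to\infty$, since otherwise it would remain in a compact set with bounded tangent. Because $\ell\ge\cosh\sigma$,
\[
 \frac{ds}{d\sigma}\approx\frac{\ell^2}{\mathsf E}\ge c\,e^{(1-C\epsilon)\sigma},
\]
with $c>0$ depending on the geodesic, and so $s\to\infty$. The past direction is symmetric. A causally complete spacetime has no proper extension, so $\exp_o$ is onto $M$.

Finally, a causal geodesic of \eqref{eq:4d} projects to a causal curve of $g$, and its vertical velocity is $O(|P|)$. The acceleration of the projection is then $O\big((|d\gamma|+|d\mathsf A|)|P|^2\big)=O(|\Psi||P|^2)$. So \eqref{eq:force} holds, and the same argument applies.
\end{proof}

\section{Extension to general slices}\label{sec:slices}

It remains to remove the radial gauge. The scale invariance of \eqref{eq:main} makes this a local matter on each dyadic annulus. Theorem \ref{thm:intro} is a consequence of Theorem \ref{thm:main} and the following lemma, because all Cauchy surfaces of a development have the same maximal development.

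\begin{lem}
Assume \eqref{eq:hyp1} and \eqref{eq:hyp2} with $\epsilon$ small. Then the development has a Cauchy surface through the origin on which the induced data are in radial gauge and satisfy \eqref{eq:free} with $C\epsilon$ in place of $\epsilon$.
\end{lem}

\begin{proof}
In this proof norms are Cartesian. Rescale each dyadic annulus to unit size and apply Cauchy stability in wave coordinates, with unit lapse and zero shift on the initial slice. The local solutions agree on overlaps. They give a development on $\mathcal U=\{|t|<\jb r/4\}$ with
\[
 |\partial^j(g-\eta)|\lesssim\epsilon\jb r^{-j},\qquad|\partial^j\psi|\lesssim\epsilon\jb r^{-\delta-j}\qquad(j\le13).
\]
By \eqref{eq:R}, the curvature is $O(\epsilon^2\jb r^{-2-2\delta})$.

Fix a radial line $c$ of the initial slice, and transport an orthonormal frame adapted to the slice at the origin in parallel along it. By \eqref{eq:hyp2}, the spacetime covariant derivatives along $c$ of its unit tangent and of the normal to the slice have integral $O(\epsilon)$. So the transported frame stays within $O(\epsilon)$ of the coordinate frame. Extend it to the wedge of points at distance less than $\jb r/8$ from $c$, by parallel transport along coordinate segments orthogonal to $c$. The extended frame is still within $O(\epsilon)$ of the coordinate frame. By the curvature bound, its connection forms are $O(\epsilon^2\jb r^{-1-2\delta})$.

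Consider the geodesic that starts at the origin tangent to $c$. As long as it stays in the wedge, the frame components of its velocity change by $O(\epsilon^2)$. Its coordinate velocity thus stays within $O(\epsilon)$ of that of $c$, and it never leaves the wedge. It follows that $\exp_o$ is defined on the whole tangent plane of the slice, that $|\exp_ox|\approx|x|$ there, and that the frame of Section \ref{sec:normal} is within $O(\epsilon)$ of the coordinate frame.

Let $F_k$ be the components, in that frame, of the $k$-th covariant derivative of the coordinates of $\psi$, pulled back to the plane. Then $|F_k|\lesssim\epsilon\jb r^{-\delta-k}$ and
\[
 dF_k=F_{k+1}*\theta+\omega*F_k .
\]
If $a$ and $\jb r\omega$ are bounded with $j-1$ weighted derivatives $\jb r\partial$, this identity bounds $j$ weighted derivatives of the $F_k$, for $j+k\le12$, and hence of $R$. Then \eqref{eq:cartan} and \eqref{eq:int} show that $a$ and $\jb r\omega$ are $O(\epsilon^2)$ with $j$ weighted derivatives. Starting from $j=0$, induction gives \eqref{eq:free} with constant $C\epsilon$.

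The differential of $\exp_o$ on the plane is within $O(\epsilon)$ of the inclusion. Its image is therefore an entire graph over $\{t=0\}$, passing through the origin, with slope $O(\epsilon)$. Every inextendible causal curve in $\mathcal U$ runs from the lower boundary to the upper one, so it crosses this graph exactly once. The graph is a Cauchy surface, and it is in radial gauge by construction.
\end{proof}

\end{document}
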